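# Alternating Least Squares in the Random Orthogonal Model: Optimal Matrix Completion without Resampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alternating least squares (ALS) is a standard practical method for low-rank matrix completion. Its known guarantees concern modified versions, which draw fresh samples in every iteration or add a penalty. Moreover, the known sample requirements of factorization methods that reuse their data are at least quadratic in the rank. We analyze the unmodified algorithm, started from the singular vectors of the observed matrix, on $n\times n$ matrices of rank $r$ with random singular vectors and condition number $\kappa$. We show that: (1) ALS converges geometrically to the hidden matrix from $O(\kappa^4 n(r+\log n))$ random entries; (2) for bounded $\kappa$, this order is optimal at every rank; and (3) for bounded $\kappa$, a constant fraction of the entries suffices at ranks proportional to $n$. The proof rests on spectral norm bounds, free of logarithmic factors, for matrices whose entries depend on the whole history of the algorithm.

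## I. Introduction

Matrix completion asks for a low-rank matrix $M$ given its entries on a set $\Omega$. A widely used method, notably in recommender systems [3], writes the estimate as $XY^T$ and fits $X$ and $Y$ in turn by least squares. It has no step size, and each update splits into one small regression per row.

The theory of this method has two gaps. First, the analyses in [4]–[7] use an independent sample in each iteration, whereas practitioners use all the data every time. Whether the algorithm works as it is actually run is a long-standing question; see the discussions in [8], [9], [14]. Second, the guarantees for factorization methods that reuse their sample require at least $nr^2$ entries [8], [10]–[13], although $M$ has only about $2nr$ degrees of freedom. These guarantees say nothing once $r$ exceeds $\sqrt n$.

We close both gaps in the *random orthogonal model* of Candès and Recht [2]. The singular vectors of $M$ are uniformly random, and each entry is observed with probability $p$.

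**Our contributions:** We study ALS with a spectral start and with no resampling, trimming, projection or penalty. For absolute constants $c$ and $c'$, the following hold with high probability.

- *Convergence:* If $np\ge c\kappa^4(r+\log n)$, the relative error after $t$ least-squares steps is at most $4^{-t}$.
- *Optimality:* If $np\le (r+\log n)/8$, the observations do not determine $M$ among the matrices of rank at most $r$.
- *Proportional rank:* For fixed $p$ and $\kappa$, ALS succeeds at every rank up to $c'pn/\kappa^4$.

To our knowledge, this is the first recovery guarantee for unmodified ALS at general rank. It is also the first, to our knowledge, with linear rank dependence for a factorization method that reuses its sample from a spectral start.

**Table I.** Entries required when $r\ge\log n$ and $\kappa=O(1)$. Here $\tilde O$ hides logarithms and $\varepsilon$ is the target accuracy. The earlier results cover worst-case incoherent matrices, while ours covers random ones.

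| | Method | Reuses one sample | Entries |
|---|---|---|---|
| [4] | ALS | no | $\tilde O(nr)\log(1/\varepsilon)$ |
| [8] | penalized ALS | yes | $\tilde O(nr^7)$ |
| [10], [11], [13] | gradient methods | yes | $\tilde O(nr^2)$ |
| [16], [17] | nuclear norm | yes | $O(nr\log n)$ |
| **This paper** | ALS | yes | $O(nr)$ |

### A. Related work

*1) Convex relaxation:* For $\mu$-incoherent matrices, order $\mu rn\log n$ entries are necessary in the worst case [15]. Ding and Chen [14] came within a factor $\log(\mu r)$ of this bound. Yan et al. [16] and Hariri [17] recently attained it. In the random orthogonal model $\mu r$ has order $r+\log n$, so these results require order $n(r+\log n)\log n$ entries.

*2) Alternating minimization:* Keshavan [4], Jain, Netrapalli and Sanghavi [5], Hardt [6], and Hardt and Wootters [7] proved convergence with fresh samples. The view of ALS as a perturbed power method comes from this line of work. Sun and Luo [8] avoid resampling by penalizing large rows. Gamarnik and Misra [18] treat the rank-one case under positivity assumptions.

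*3) Other nonconvex methods:* Leave-one-out arguments show that gradient methods need no resampling or explicit incoherence control [12]–[14], at a cost at least quadratic in $r$. Kelner et al. [19] reach $nr^{1+o(1)}$ entries, up to logarithms, for random subspaces with a different multistage algorithm. For Gaussian measurements, Stöger and Zhu [20] obtained linear rank dependence for gradient descent; see also [21], [22]. That setting has a restricted isometry property on all low-rank matrices, which entry sampling lacks.

*4) Connection with hypergraph clustering:* A similar difficulty arises in the work of Ahn, Lee and Suh [1]. They follow a spectral estimate by a node-by-node refinement, and they must bound the norm of a matrix with dependent entries. Extending [23], [24], they avoid the logarithmic loss of matrix concentration as follows. They fix a test vector from a net, express the tested quantity through the underlying independent variables, and apply a scalar inequality. A separate condition keeps the weight of each row bounded.

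Our Lemma 3 resembles this argument, with two differences. Our matrices are nonlinear functions of the independent variables, so the scalar inequality is Gaussian concentration. In addition, the row condition, which [1] enforces by deleting heavy rows, is shown here to hold automatically. We borrow the leave-one-out idea [12], [14], a Gaussian inequality of Pisier [25], and the comparison of trace moments with a smaller matrix due to Bandeira and van Handel [26].

### B. Paper organization

Sec. II defines the model, and Sec. III states the algorithm and the results. Sec. IV proves the main theorem, with the proofs of the lemmas deferred to the appendices. Sec. V discusses the scope of the result, Sec. VI gives an application, and Sec. VII concludes.

### C. Notations

We write $F_i$ for the $i$th row of a matrix $F$, and $\mathrm{col}(F)$ for its column space. The spectral and Frobenius norms are $\|F\|$ and $\|F\|_F$. The entrywise product is $\circ$, the all-ones matrix is $J$, and $\dagger$ denotes the pseudoinverse. The operator $\mathcal P_\Omega$ sets the entries outside $\Omega$ to zero. Constants in $O(\cdot)$ are absolute.

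## II. The Random Orthogonal Model

*1) Model:* Fix $\Sigma=\mathrm{diag}(\sigma_1,\dots,\sigma_r)$ with $\sigma_1\ge\dots\ge\sigma_r>0$, and let $\kappa=\sigma_1/\sigma_r$.

**Definition 1.** Let $U,V$ be independent and uniformly distributed among the $n\times r$ matrices with orthonormal columns, and put $M=U\Sigma V^T$. Independently of $M$, each position belongs to $\Omega$ with probability $p$, independently of the other positions.

**Example 1** (Gaussian factors). Let $M=H_1H_2^T$, where $H_1,H_2$ are independent $n\times r$ standard Gaussian matrices. The law of $M$ is invariant under orthogonal transformations on either side. Given its singular values, $M$ therefore follows Definition 1.

*2) Performance metric:* An algorithm receives $\Omega$, $\mathcal P_\Omega(M)$ and $r$. The error of an estimate $Z$ is $\|Z-M\|_F/\|M\|_F$.

## III. Main Results

### A. Alternating least squares

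**Algorithm 1** (ALS)

1. **Input:** $\Omega$, $\mathcal P_\Omega(M)$ and $r$.
2. **Spectral start:** Let the columns of $Y$ be the top $r$ right singular vectors of $\mathcal P_\Omega(M)$.
3. **Refinement:** For $t=1,2,\dots$, minimize $\|\mathcal P_\Omega(XY^T-M)\|_F$ over $X$ if $t$ is odd, and over $Y$ if $t$ is even.
4. **Output:** $Z_t=XY^T$ after step $t$.

One refinement step takes $O(|\Omega|r^2+nr^3)$ operations. Its result $Z_t$ depends on the fixed factor only through the column space of that factor.

### B. Theoretical guarantees

**Theorem 1.** There are absolute constants $c_0,c_1>0$ such that the following holds. If
$$np\ge c_0\kappa^4(r+\log n),$$
then with probability at least $1-\exp(-c_1np/\kappa^4)$, every least-squares problem in Algorithm 1 has a unique solution, and
$$\|Z_t-M\|_F\le 4^{-t}\|M\|_F\qquad\text{for all }t\ge1 .$$

*Proof:* See Sec. IV. ∎

In particular, for fixed $p$ and $\kappa$ and large $n$, the theorem covers all $r\le pn/(2c_0\kappa^4)$.

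**Corollary 1** (Gaussian factors). In Example 1, the conclusion of Theorem 1 holds with probability $1-O(e^{-c'np})$ whenever $np\ge c(r+\log n)$, for absolute constants $c,c'>0$.

*Proof:* For large $c$ we have $r\le n/16$. By fact (T2) in the appendices, the singular values of $H_1$ and $H_2$ lie in $[\sqrt n/2,3\sqrt n/2]$ except with probability $4e^{-n/32}$. Then $\kappa\le9$, and we apply Theorem 1 conditionally on the singular values of $M$. ∎

For bounded $\kappa$, the order of the sampling rate cannot be improved. We include the standard argument.

**Proposition 1.** If $np\le(r+\log n)/8$, then with probability at least $1-e^{-\sqrt n}$, infinitely many matrices of rank at most $r$ agree with $M$ on $\Omega$.

*Proof:* Call a row deficient if it has fewer than $r$ observed entries. If $r\ge\log n$, Markov's inequality shows that a row is deficient with probability at least $3/4$. Otherwise $np\le\frac14\log n$, and a row is empty with probability $(1-p)^n\ge e^{-2np}\ge n^{-1/2}$. The rows are independent, so some row $i$ is deficient with the stated probability. Choose a nonzero $w\in\mathrm{col}(V)$ that vanishes at the observed positions of that row. Then $M+se_iw^T$ agrees with $M$ on $\Omega$ for every $s$. ∎

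## IV. Proofs

The proof has three parts. We first write ALS in coordinates and approximate it by a finite sequence of explicit steps. We then run an induction along this sequence. If the earlier terms are small in a norm adapted to $\Omega$, the next term is a Lipschitz function of $(U,V)$, and concentration makes it small in that norm too. Finally, we transfer the bounds to ALS and deduce contraction.

### A. Setup

Scale $M$ so that $\sigma_r=1$, and put $S=\Sigma^{-1}$, so $\|S\|=1$. Let $R_{ij}=1/p$ on $\Omega$ and $R_{ij}=0$ elsewhere, and let $\Xi=R-J$.

We choose, in this order, a large constant $c_2\ge1$, a small constant $\eta>0$, and a large $c_0$. Constants in $O(\cdot)$ do not depend on these choices. Set
$$\lambda=c_2\kappa,\qquad \rho=\lfloor\eta^6np/\lambda^4\rfloor,\qquad \epsilon=\sqrt{\rho/(np)} .$$
Since $n\ge np\ge c_0$, we may assume that $n$ is large. For large $c_0$,
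$$\epsilon\lambda^2\le\eta^3,\qquad \rho\ge\max\{r,40\log n\},\qquad 2^{-n}\le\eta\sqrt p. \tag{1}$$

A *line* $\ell$ is a row or a column of the $n\times n$ array. Let $I_\ell\subset[n]$ be its set of observed positions, and let $D_\ell=p^{-1}\mathrm{diag}(\mathbf 1_{I_\ell})$. Let $\mathcal D$ consist of the identity and the $2n$ matrices $D_\ell$. For $F\in\mathbb R^{n\times r}$, define the *local norm*
$$\|F\|_\Omega=\max_{D\in\mathcal D}\|D^{1/2}F\| .$$
It satisfies $\|F\|\le\|F\|_\Omega\le p^{-1/2}\|F\|$ and $\|FQ\|_\Omega\le\|F\|_\Omega\|Q\|$.

An *input* is any pair $g=(U,V)$ of $n\times r$ matrices, not necessarily with orthonormal columns. Write $|g-g'|=\|U-U'\|_F+\|V-V'\|_F$. The *deletion* $g^\ell$ is obtained by setting $U_i=0$ if $\ell$ is row $i$, and $V_j=0$ if $\ell$ is column $j$.

**Definition 2.** An input is *admissible* if:

- (A1) $\|U^TDU-I\|\le\eta$ and $\|V^TDV-I\|\le\eta$ for all $D\in\mathcal D$;
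- (A2) $|\langle\Xi\circ(UQ^T),PV^T\rangle|\le\eta\|P\|_F\|Q\|_F$ for all $P,Q\in\mathbb R^{n\times r}$;
- (A3) $\|\Xi\circ(U\Sigma V^T)\|\le\eta^2$.

These conditions are unchanged when $(U,V,\Xi)$ is replaced by $(V,U,\Xi^T)$.

### B. Coordinates and the reference sequence

We describe a step that updates the left factor. For the other steps, replace $(U,V,\Xi)$ by $(V,U,\Xi^T)$ throughout. For an input $g$ and $A,B\in\mathbb R^{n\times r}$, put $Y=V+AS$ and
$$\begin{aligned}
\Delta(B,A)&=BY^T+UA^T,\\
\mathcal F(B,A)&=BY^TY+UA^TAS+(\Xi\circ\Delta(B,A))Y,\\
\Pi(A)&=(\Xi\circ(U\Sigma V^T))Y,\\
\Gamma(B)&=(I-UU^T)B(I+SU^TB)^\dagger .
\end{aligned}$$

Suppose that $U,V$ have orthonormal columns and $V^TA=0$, and write $X=U\Sigma+B$. Then these maps have the following meaning.

- We have $XY^T-M=\Delta(B,A)$ and $(R\circ(XY^T-M))Y=\mathcal F(B,A)$. Thus $\mathcal F(B,A)=0$ is the normal equation of ALS.
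- We have $(R\circ M)Y=U\Sigma+\Pi(A)$. Thus $\Pi$ is one step of the power method.
- If $\|B\|<1$, then $X(U^TX)^{-1}=U+\Gamma(B)S$ and $U^T\Gamma(B)=0$. Thus $\Gamma(B)$ is the coordinate of $\mathrm{col}(X)$ for the next step.

**Lemma 1.** Let $g,g'$ be admissible, and let a prime on a map mean evaluation at $g'$. In (a)–(c), assume $\|A\|_\Omega,\|A'\|_\Omega\le6\eta$ and put $\delta=\|A-A'\|_F+|g-g'|$.

(a) Row $i$ of $\mathcal F(B,A)-\mathcal F(\tilde B,A)$ equals $(B_i-\tilde B_i)K_i$, where $K_i=Y^TD_iY$ and $D_i$ belongs to row $i$. For all $D\in\mathcal D$ we have $\|Y^TDY-I\|=O(\eta)$. In particular, $\|Y\|_\Omega\le2$.

(b) If $\|B\|_\Omega\le\eta$ and $\|\Xi\circ\Delta(B,A)\|\le\eta^2$, then
$$\|\mathcal F'(B,A')-\mathcal F(B,A)\|_F=O(\eta)\,\delta .$$

(c) $\|\Pi'(A')-\Pi(A)\|_F\le\eta^2\delta+O(\kappa)|g-g'|$.

(d) If $\|B\|,\|B'\|\le2\eta$, then $\|\Gamma(B)\|\le2\|B\|$, $\|\Gamma(B)\|_\Omega\le3\|B\|_\Omega$, and
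$$\|\Gamma'(B')-\Gamma(B)\|_F\le2\|B-B'\|_F+|g-g'| .$$

*Proof:* See Appendix A. ∎

Applying (b) with $A=B=0$ and $g'=g$ gives
$$\|\mathcal F(0,A)\|_F=O(\eta)\|A\|_F\qquad\text{whenever }\|A\|_\Omega\le6\eta. \tag{2}$$

We now define the *reference sequence* for an arbitrary input. It is used only in the analysis. Start from $A_0=0$. Stage $h=1,\dots,4n$ updates the left factor if $h$ is odd and the right factor if $h$ is even.

- For $h\le2n$, let $B_h=\Pi(A_{h-1})$.
- For $h>2n$, let $B_{h,0}=0$ and $B_{h,k+1}=B_{h,k}-\mathcal F(B_{h,k},A_{h-1})$ for $0\le k<n$. Let $B_h=B_{h,n}$.
- In both cases, let $A_h=\Gamma(B_h)$.

Here $h$ and $k$ index the sequence, not rows. We call the matrices $B_h$ with $h\le2n$, and all the $B_{h,k}$, the *states*. There are at most $3n^2$ of them. Two properties follow by induction from the formulas.

*Parity.* Call a function of $g$ *left* if it is odd in $U$ and even in $V$, and *right* if the reverse holds. The matrices produced in odd stages are left, and those produced in even stages are right.

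*Deletion.* A state evaluated at $g^\ell$ does not depend on $I_\ell$. Indeed, suppose $U_i=0$. Then row $i$ vanishes in every matrix produced in an odd stage. So every matrix that is multiplied entrywise by $\Xi$ vanishes on row $i$, and every matrix multiplied by $\Xi^T$ vanishes on column $i$. The case $V_j=0$ is symmetric.

### C. Concentration lemmas

Generate the random input from a pair $G=(G_1,G_2)$ of independent $n\times r$ standard Gaussian matrices, by
$$U=G_1(G_1^TG_1)^{-1/2},\qquad V=G_2(G_2^TG_2)^{-1/2}.$$
We write $\Pr_G$ and $\mathbb E_G$ for probability and expectation with $\Omega$ fixed. A set of values of $G$ is *symmetric* if it is invariant under $G_1\mapsto-G_1$ and $G_2\mapsto-G_2$. Let $\mathcal H$ be the set on which all singular values of $G_1$ and $G_2$ are at least $\sqrt n/2$.

Let $\mathcal G_0\subset\mathcal H$ be the symmetric set on which:

- all rows of $U$ and $V$ have norm at most $5\sqrt{\rho/n}$; and
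- $g$ and all its deletions are admissible.

**Lemma 2.** With probability $1-O(n)e^{-\rho}$, the set $\Omega$ has both of the following properties.

(a) Let $\mathcal G\subset\mathcal H$ be symmetric. Let $P$ be a left function and $Q$ a right function, which on $\mathcal G$ are $a$- and $b$-Lipschitz from $|\cdot|$ to the Frobenius norm. Then $\|\Xi\circ(PQ^T)\|=O(\epsilon ab)$ on $\mathcal G$, outside a set of $G$-probability $e^{-2\rho}$.

(b) $\Pr_G(\mathcal G_0)\ge1-O(n)e^{-\rho}$.

*Proof:* See Appendix B. ∎

Call $F$ *$\lambda$-stable on $\mathcal G$* if
$$\|F(g)-F(g')\|_F\le\lambda|g-g'|$$
whenever $g$ comes from $\mathcal G$, and $g'$ either comes from $\mathcal G$ or is a deletion of an input that does. If $\mathcal G\subset\mathcal G_0$, stability gives
$$\|F(g)-F(g^\ell)\|_F\le5\lambda\sqrt{\rho/n}=5\epsilon\lambda\sqrt p. \tag{3}$$

**Lemma 3.** Fix a state $F$ and a number $\mu\ge5\epsilon\lambda$. With probability at least $1-2ne^{-\rho}$, the set $\Omega$ has the following property. Let $\mathcal G\subset\mathcal G_0$ be symmetric with $\Pr_G(\mathcal G)\ge1/2$. Suppose that $F$ is $\lambda$-stable on $\mathcal G$ and that $\|F\|\le\mu$ there. Then $\|F\|_\Omega=O(\mu)$ on $\mathcal G$, outside a set of $G$-probability $2ne^{-\rho}$.

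*Proof:* See Appendix C. ∎

**Remark 1** (Where the rank is saved). The usual analyses require the initial error to be small in Frobenius norm. That norm is about $\sqrt r$ times the spectral norm, which costs a second factor $r$ in the sample size. Here the Frobenius norm controls only *differences* between trajectories. Lemmas 2 and 3 turn this control into spectral bounds. The net in Lemma 3 has $e^{O(r)}$ points and there are $2n$ lines, so $r$ and $\log n$ enter additively.

### D. The reference sequence stays small

**Proposition 2.** With probability $1-O(n^3)e^{-\rho}$ over $\Omega$ and $G$, we have $G\in\mathcal G_0$, and every state $F$ satisfies
$$\|F\|_\Omega\le\eta,\qquad\text{and}\qquad\|\Xi\circ\Delta(F,A_{h-1})\|\le\eta^2\ \text{ if }F=B_{h,k}. \tag{4}$$

*Proof:* Let $\mu=c_3\eta^2$, where $c_3\ge1$ is the absolute constant fixed below. Then $\mu\ge5\epsilon\lambda$ by (1). Fix an $\Omega$ for which Lemma 2 holds and Lemma 3 holds for every state.

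List the states as $F^{(1)},F^{(2)},\dots$ in order of construction. Let $\mathcal G_s$ be the symmetric subset of $\mathcal G_0$ on which the first $s$ states satisfy (4). We prove by induction that
$$F^{(s)}\text{ is }\lambda\text{-stable on }\mathcal G_{s-1},\qquad \Pr\nolimits_G(\mathcal G_{s-1}\setminus\mathcal G_s)\le3ne^{-\rho}.$$
By (1), this keeps every $\Pr_G(\mathcal G_s)$ above $1/2$, and it proves the proposition.

Let $F=F^{(s)}$ belong to stage $h$, and write $A=A_{h-1}$. The earlier states are $\lambda$-stable on $\mathcal G_{s-1}$ and have local norm at most $\eta$ there. By (3), their local norms at deletions are at most $\eta+5\epsilon\lambda\le2\eta$. Lemma 1(d) then shows that $A$ is $3\lambda$-stable, with $\|A\|_\Omega\le6\eta$ at all these inputs.

We claim that $F$ is $\lambda$-stable on $\mathcal G_{s-1}$ and that $\|F\|=O(\eta^2)$ there. This is trivial if $F=B_{h,0}=0$. Two cases remain.

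*Case 1: $F=\Pi(A)$.* By Lemma 1(c), the stability constant is at most $\eta^2(3\lambda+1)+O(\kappa)$. This is at most $\lambda$ when $c_2$ is large. By (A3), $\|F\|\le2\eta^2$.

*Case 2: $F=B-\mathcal F(B,A)$, where $B$ is the preceding state.* Let $B',A',F'$ be the values at $g'$. Then
$$F'-F=\big[B'-B-\mathcal F'(B',A')+\mathcal F'(B,A')\big]-\big[\mathcal F'(B,A')-\mathcal F(B,A)\big].$$
Row $i$ of the first bracket is $(B'_i-B_i)(I-K_i')$. Lemma 1(b) applies to the second bracket, because $B$ satisfies (4) at $g$. So the stability constant is $O(\eta)(\lambda+3\lambda+1)\le\lambda$. Moreover,
$$F=B(I-Y^TY)-UA^TAS-(\Xi\circ\Delta(B,A))Y,$$
and each of the three terms has spectral norm $O(\eta^2)$.

This proves the claim. We choose $c_3$ so that $\|F\|\le\mu$ in all cases. Lemma 3 now gives $\|F\|_\Omega=O(\eta^2)\le\eta$, outside probability $2ne^{-\rho}$.

If $F=B_{h,k}$, we also apply Lemma 2(a) to the two terms of $\Delta(F,A)=FY^T+UA^T$, transposing if $h$ is even. All four factors are $O(\lambda)$-Lipschitz. Hence $\|\Xi\circ\Delta(F,A)\|=O(\epsilon\lambda^2)\le\eta^2$, outside probability $2e^{-2\rho}$. This completes the induction. ∎

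### E. Proof of Theorem 1

We work on the event of Proposition 2. By (1), it has probability at least $1-e^{-\rho/2}$, which is of the required form. The rest of the argument is deterministic. Note that $\|A_h\|_\Omega\le3\eta$ for all $h\le 4n$.

*Step 1: the spectral start.* Let $\tilde M=R\circ M$. By (A3), $\sigma_r(\tilde M)\ge1-\eta^2$ and $\sigma_{r+1}(\tilde M)\le\eta^2$. So the top right singular subspace $\mathcal Y$ of dimension $r$ is well defined. Every unit vector $v\in\mathrm{col}(V)$ has $\|\tilde Mv\|\ge1-\eta^2$, and hence is not orthogonal to $\mathcal Y$. It follows that $(\tilde M^T\tilde M)^k\,\mathrm{col}(V)\to\mathcal Y$ as $k\to\infty$.

In coordinates, multiplication by $\tilde M$ or $\tilde M^T$ is the map $A\mapsto\Gamma(\Pi(A))$. By (A3) and Lemma 1(d), this map preserves the ball $\|A\|\le6\eta$. It is also $2\eta^2$-Lipschitz on that ball in Frobenius norm. So its even iterates from $0$ converge to a limit $A^*_{2n}$, and
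$$\mathcal Y=\mathrm{col}(V+A^*_{2n}S),\qquad V^TA^*_{2n}=0,\qquad\|A^*_{2n}-A_{2n}\|_F\le(2\eta^2)^{2n}\sqrt r\le2^{-n}.$$

For $h>2n$, let $B_h^*$ solve $\mathcal F(B_h^*,A^*_{h-1})=0$, and let $A_h^*=\Gamma(B_h^*)$. We will show that
$$\|A_{h-1}^*\|_\Omega\le6\eta,\qquad\|B_h^*\|\le2\eta\qquad\text{for all }h>2n. \tag{5}$$
The first bound makes every $K_i$ invertible, so $B_h^*$ exists and is unique. By Sec. IV-B, these matrices then describe step $t=h-2n$ of Algorithm 1.

*Step 2: ALS follows the reference sequence.* Let $2n<h\le4n$, and assume $\|A^*_{h-1}-A_{h-1}\|_F\le2^{-n}$. By (1), $\|A^*_{h-1}\|_\Omega\le4\eta$.

Each inner step of stage $h$ multiplies row $i$ of the residual $\mathcal F(B_{h,k},A_{h-1})$ by $I-K_i$. Together with (2), this gives $\|\mathcal F(B_h,A_{h-1})\|_F\le8^{-n}\sqrt n$. Lemma 1(a), Lemma 1(b) and (4) now yield
$$\|B_h^*-B_h\|_F\le2\|\mathcal F(B_h,A^*_{h-1})\|_F\le2\cdot8^{-n}\sqrt n+O(\eta)2^{-n}\le2^{-n-1}.$$
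Hence $\|B_h^*\|\le2\eta$, and Lemma 1(d) gives $\|A_h^*-A_h\|_F\le2^{-n}$. By induction, (5) holds for $h\le4n$.

*Step 3: contraction.* Whenever $\|A^*_{h-1}\|_\Omega\le6\eta$, Lemma 1(a) and (2) give
$$\|B_h^*\|_F\le2\|\mathcal F(0,A^*_{h-1})\|_F\le\tfrac18\|A^*_{h-1}\|_F .$$
If also $\|B_h^*\|\le2\eta$, then Lemma 1(d) gives $\|A_h^*\|_F\le\frac14\|A^*_{h-1}\|_F$. In particular, $\|A^*_{4n}\|_F\le4^{-2n}\sqrt r\le\eta\sqrt p$. From then on, the Frobenius bounds alone imply (5). So (5) and the contraction hold for all $h>2n$.

Finally, let $h=2n+t$. Up to transposition, $Z_t-M=\Delta(B_h^*,A^*_{h-1})$. Therefore
$$\|Z_t-M\|_F\le2\|A^*_{h-1}\|_F\le2\cdot4^{-(t-1)}\cdot6\eta\sqrt r\le4^{-t}\|M\|_F,$$
where we used $\|M\|_F\ge\sqrt r$ and $\eta\le1/48$. ∎

## V. Discussion

### A. Scope

Theorem 1 concerns square matrices, noiseless observations and random singular vectors. The randomness of $U$ and $V$ is essential to Lemmas 2 and 3. We do not prove the corresponding statement for every incoherent matrix. In that setting $\mu rn\log n$ entries can be necessary [15], so our rate cannot hold there.

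### B. Sharpness

Theorem 1 and Proposition 1 determine the sample complexity of ALS up to a constant factor when $\kappa$ is bounded. We do not claim that the factor $\kappa^4$ is sharp. It arises because the power steps have stability constant $O(\kappa)$, and Lemma 2(a) uses the product of two such constants.

## VI. Application

When the measurements can be designed, Theorem 1 gives a sketch for any fixed matrix, with no incoherence assumption.

**Corollary 2.** Let $M_0$ be an $n\times n$ matrix of rank $r$ and condition number $\kappa$. Let $Q_1,Q_2$ be independent Haar orthogonal matrices, and record the entries of $Q_1M_0Q_2^T$ on $\Omega$. If $np\ge c_0\kappa^4(r+\log n)$, then, with the probability stated in Theorem 1, Algorithm 1 applied to this sketch satisfies
$$\|Q_1^TZ_tQ_2-M_0\|_F\le4^{-t}\|M_0\|_F\qquad\text{for all }t\ge1 .$$

*Proof:* The matrix $Q_1M_0Q_2^T$ follows Definition 1. ∎

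All the recorded numbers are bilinear forms of $M_0$ in the same $2n$ vectors, namely the rows of $Q_1$ and $Q_2$.

## VII. Conclusion

For well-conditioned matrices in the random orthogonal model, unmodified ALS with a spectral start converges from order $n(r+\log n)$ entries, and this order is optimal. Three questions remain.

- **Worst-case matrices:** Does ALS succeed with $O(\mu rn\log n)$ entries for every well-conditioned $\mu$-incoherent matrix?
- **Condition number:** What is the true dependence of ALS on $\kappa$?
- **Random start:** Can the spectral start be replaced by a random one at the same sampling rate?

## Appendices

We use the following standard facts. Here $G$ and $G'$ are independent standard Gaussian vectors.

- **(T1)** If $f$ is real valued and $L$-Lipschitz, then $\mathrm{Var}\,f(G)\le L^2$ and $\Pr(f(G)>\mathbb Ef(G)+s)\le e^{-s^2/(2L^2)}$ [27].
- **(T2)** For $m\ge r$, the singular values of an $m\times r$ standard Gaussian matrix lie within $\sqrt r+s$ of $\sqrt m$, except with probability $2e^{-s^2/2}$ [28].
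- **(T3)** A Lipschitz map from a subset of one Euclidean space to another extends to the whole space with the same constant [29].
- **(T4)** Let $f$ be vector valued and locally Lipschitz, with derivative $\partial f$ of polynomial growth. For convex $\Psi\ge0$, we have $\mathbb E\Psi(f(G)-\mathbb Ef(G))\le\mathbb E\Psi(\frac\pi2\,\partial f(G)[G'])$ [25].

### Appendix A: Proof of Lemma 1

We first show that for all $P,Q,Y\in\mathbb R^{n\times r}$,
$$\|(\Xi\circ PQ^T)Y\|_F\le2\|Y\|_\Omega\min\{\|P\|_F\|Q\|_\Omega,\ \|P\|_\Omega\|Q\|_F\}. \tag{6}$$
Let $W\in\{R,J\}$ and $Z=PQ^T$. Row $i$ of $(W\circ Z)Y$ is $Z_iDY$ for some $D\in\mathcal D$. Hence
$$\|(W\circ Z)Y\|_F^2\le\|Y\|_\Omega^2\sum_{i,j}W_{ij}Z_{ij}^2 .$$
Taken row by row, the sum is at most $\|P\|_F^2\|Q\|_\Omega^2$. Taken column by column, it is at most $\|P\|_\Omega^2\|Q\|_F^2$. Since $\Xi=R-J$, (6) follows.

Below, a dot denotes the primed quantity minus the unprimed one. By (A1), $U,V,U',V'$ have local norm at most $\sqrt{1+\eta}$. Also $\|\dot Y\|_F\le\delta$.

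(a) The formula for row $i$ follows from the definition of $\mathcal F$. Furthermore,
$$\|Y^TDY-I\|\le\eta+2\|V\|_\Omega\|A\|_\Omega+\|A\|_\Omega^2=O(\eta).$$

(b) The terms $BY^TY$ and $UA^TAS$ each change by $O(\eta)\delta$ in Frobenius norm, because $\|B\|,\|A\|,\|A'\|=O(\eta)$. Write $\Delta=\Delta(B,A)$. With $B$ held fixed, $\dot\Delta=B\dot Y^T+\dot UA^T+U'\dot A^T$. So the last term of $\mathcal F$ changes by
$$(\Xi\circ\Delta)\dot Y+(\Xi\circ B\dot Y^T)Y'+(\Xi\circ\dot UA^T)Y'+(\Xi\circ U'\dot A^T)A'S+(\Xi\circ U'\dot A^T)V'.$$
The first summand has Frobenius norm at most $\eta^2\delta$. The next three are $O(\eta)\delta$ by (6). The last is at most $\eta\delta$ by (A2) for $g'$.

(c) The difference equals
$$(\Xi\circ U\Sigma V^T)\dot Y+\big(\Xi\circ(\dot U(V'\Sigma)^T+(U\Sigma)\dot V^T)\big)Y'.$$
Apply (A3) to the first term and (6) to the second.

(d) Put $T=(I+SU^TB)^{-1}$, so that $\|T\|\le(1-4\eta)^{-1}$. We have $\|I-UU^T\|\le1$ and $\|(I-UU^T)B\|_\Omega\le(2+\eta)\|B\|_\Omega$. These give the first two bounds. For the third, write
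$$\Gamma'(B')-\Gamma(B)=(I-UU^T)\dot BT+(UU^T-U'U'^T)B'T+(I-U'U'^T)B'\dot T,$$
where $\dot T=T'S(U^TB-U'^TB')T$. The Frobenius norm of the right side is at most $(1+O(\eta))\|\dot B\|_F+O(\eta)\|\dot U\|_F$. ∎

### Appendix B: Proof of Lemma 2

*1) A moment bound:* Let $u_i$ and $v_j$ be independent standard Gaussian vectors in $\mathbb R^r$. For a square array $W$, define two random matrices:

- $\mathcal M_1(W)$ has entries $W_{ij}\langle u_i,v_j\rangle$;
- $\mathcal M_2(W)$ has $r\times r$ blocks $W_{ij}v_ju_i^T$.

We claim that both satisfy
$$\big(\mathbb E_{\Omega,G}\|\mathcal M(\Xi)\|^{2\rho}\big)^{1/(2\rho)}=O(\epsilon n). \tag{7}$$

Put $k=\rho$ and $d=np\ge k$. Expand $\mathrm{tr}(\mathcal M\mathcal M^T)^k$ over the closed bipartite walks $(i_1,j_1,\dots,i_k,j_k)$. Each term is a product of $2k$ entries of $W$ and a product of inner products of the Gaussian vectors. The Gaussian factor is a polynomial with nonnegative coefficients. Its expectation $w$ is therefore nonnegative. It depends only on the *shape* of the walk, meaning the pattern of equalities among the $i$'s and among the $j$'s.

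We have $\mathbb E\,\Xi_{ij}=0$ and $|\mathbb E\,\Xi_{ij}^m|\le p^{1-m}$ for $m\ge2$. So a shape contributes only if it traverses each of its edges at least twice. If such a shape has $v$ vertices and $e$ distinct edges, then $v-1\le e\le k$. Its total contribution is at most
$$n^vp^{e-2k}w\le n\,d^{\,v-1}p^{-2k}w\le n\,p^{-2k}(d/k)^k\,k^vw .$$

Now let $J_0$ be the $2k\times2k$ all-ones array. Every shape occurs at least $k^v$ times in the expansion for $J_0$, and all terms in that expansion have nonnegative expectation. Hence
$$\mathbb E\|\mathcal M(\Xi)\|^{2k}\le n\,p^{-2k}(d/k)^k\;\mathbb E\,\mathrm{tr}\big(\mathcal M(J_0)\mathcal M(J_0)^T\big)^k .$$

Let $H_1,H_2$ be the $2k\times r$ matrices with rows $u_i$ and $v_j$. Then $\mathcal M_1(J_0)=H_1H_2^T$, and the bilinear form of $\mathcal M_2(J_0)$ is $(P,Q)\mapsto\langle PH_2^T,H_1Q^T\rangle$. Both matrices have norm at most $\|H_1\|\|H_2\|$ and dimension at most $2k^2$. Since $r\le k$, (T2) bounds the expected trace by $2k^2\,O(k)^{2k}$. Finally, $\sqrt{dk}/p=\epsilon n$ and $(2nk^2)^{1/(2k)}=O(1)$. This proves (7).

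By Markov's and Chernoff's inequalities, with probability $1-O(n)e^{-\rho}$ the set $\Omega$ satisfies
$$\big(\mathbb E_G\|\mathcal M(\Xi)\|^{2\rho}\big)^{1/(2\rho)}=O(\epsilon n),\qquad \big||I_\ell|-np\big|\le2\epsilon np, \tag{8}$$
for both matrices and all lines. Fix such an $\Omega$.

*2) Extension:* On $\mathcal H$, the matrix $(\sqrt n/2)U$ is the nearest point to $G_1$, in Frobenius norm, in the convex set $\{F:\|F\|\le\sqrt n/2\}$. The same holds for $V$ and $G_2$. Nearest-point maps onto convex sets are 1-Lipschitz. Hence $|g-g'|\le3\|G-G'\|/\sqrt n$ on $\mathcal H$, where $\|G-G'\|$ is the Euclidean distance.

Let $F$ be a left or right function that is $a$-Lipschitz on a symmetric set $\mathcal G\subset\mathcal H$. Extend it by (T3), and average the extension over the four sign changes, with the signs prescribed by its parity. This gives a function $\bar F$ of $G$ that agrees with $F$ on $\mathcal G$, has the same parity, and is $(3a/\sqrt n)$-Lipschitz everywhere. By parity, $\mathbb E_G\bar F=0$.

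*3) Proof of (a):* Put $a'=3a/\sqrt n$ and $b'=3b/\sqrt n$. For a random matrix $Z$, write $N(Z)=(\mathbb E\|\Xi\circ Z\|^{2\rho})^{1/(2\rho)}$, with $\Omega$ fixed. The product $\bar P\bar Q^T$ is odd in $G_1$, so it has mean zero. By (T4),
$$N(\bar P\bar Q^T)\le\tfrac\pi2N\big(\partial\bar P[G']\,\bar Q^T\big)+\tfrac\pi2N\big(\bar P\,\partial\bar Q[G']^T\big).$$

Let $H,H'$ be new independent $n\times r$ standard Gaussian matrices. Given $G$, the matrix $\partial\bar P[G']$ is centered Gaussian, with covariance at most $a'^2I$. Adding an independent centered Gaussian matrix turns it into a copy of $a'H$. So Jensen's inequality gives
$$N(\partial\bar P[G']\,\bar Q^T)\le a'N(H\bar Q^T).$$
Now condition on $H$, and apply (T4) and the same comparison to the centered function $\bar Q$. This gives $N(H\bar Q^T)\le\frac\pi2b'N(HH'^T)$.

The second term is handled in the same way. Since $\Xi\circ HH'^T$ is a copy of $\mathcal M_1(\Xi)$, (8) gives $N(\bar P\bar Q^T)=O(a'b'\epsilon n)=O(\epsilon ab)$. Markov's inequality proves (a).

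*4) Proof of (b):* Each of the following estimates holds outside $G$-probability $O(n)e^{-\rho}$.

By (T2) and (8), $\|G_m^TDG_m/n-I\|=O(\epsilon)$ for $m=1,2$ and all $D\in\mathcal D$. The case $D=I$ gives $G\in\mathcal H$. It follows that (A1) holds with $O(\epsilon)$ in place of $\eta$.

By (T1), the rows of $G_1$ and $G_2$ have norm at most $\sqrt r+\sqrt{2\rho}$. So the rows of $U$ and $V$ have norm at most $5\sqrt{\rho/n}$.

The form in (A2) is the bilinear form of $\mathcal M_2(\Xi)$, built from the rows of $G_1$ and $G_2$, evaluated at $P(G_2^TG_2)^{-1/2}$ and $Q(G_1^TG_1)^{-1/2}$. On $\mathcal H$ its norm is at most $4\|\mathcal M_2(\Xi)\|/n$. By (8) and Markov's inequality, this is $O(\epsilon)$.

Part (a), applied on $\mathcal H$ to $U\Sigma$ and $V$, gives $\|\Xi\circ M\|=O(\epsilon\kappa)\le\eta^2$. This is (A3).

Finally, a deletion changes $U^TDU$ or $V^TDV$ by at most $25\rho/(np)=25\epsilon^2$ in norm. In (A2) and (A3), it only removes one line from the sum or from the matrix, which does not increase the norm. So $g$ and all its deletions are admissible. ∎

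### Appendix C: Proof of Lemma 3

Put $b=9\lambda^2/n$. Since $\mu\ge5\epsilon\lambda$, we have $\rho b\le p\mu^2$. Fix a $1/2$-net $\mathcal N$ of the unit sphere of $\mathbb R^r$ with at most $5^r\le e^{2\rho}$ points.

*1) The event for $\Omega$:* Fix a line $\ell$ and a vector $y\in\mathcal N$. Let $F^\ell=F(g^\ell)$ if $\|F(g^\ell)\|\le2\mu$, and let $F^\ell=0$ otherwise. Define
$$k_j=\min\{\mathbb E_G(F^\ell y)_j^2,\ b\},\qquad j\in[n].$$
Then $\sum_jk_j\le4\mu^2$. By the deletion property in Sec. IV-B, the numbers $k_j$ do not depend on $I_\ell$. Conditioning on the rest of $\Omega$, we obtain
$$\mathbb E\exp\Big(\sum_{j\in I_\ell}k_j/b\Big)\le\exp\Big((e-1)p\sum_jk_j/b\Big)\le\exp(8p\mu^2/b).$$
So, except with probability $e^{-3\rho}$,
$$\sum_{j\in I_\ell}k_j\le8p\mu^2+3\rho b\le11p\mu^2. \tag{9}$$
Hence (9) holds for all $\ell$ and $y$ with probability at least $1-2ne^{-\rho}$. This event does not refer to $\mathcal G$. Fix an $\Omega$ in it, and let $\mathcal G$ be as in the lemma.

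*2) One line and one test vector:* Let $\bar F$ be the extension of $F$ from $\mathcal G$ constructed in Appendix B. It is centered and $\sqrt b$-Lipschitz. Put
$$h_j=\mathbb E_G\big[(Fy)_j^2\mathbf 1_{\mathcal G}\big],\qquad e_j=\mathbb E_G\big[((F-F^\ell)y)_j^2\mathbf 1_{\mathcal G}\big].$$
By (T1), $h_j\le b$.

On $\mathcal G$, (3) gives $\|F(g)-F(g^\ell)\|_F\le\mu\sqrt p$. So $F^\ell=F(g^\ell)$ there, and $\sum_je_j\le p\mu^2$.

If $k_j=b$, then $h_j\le k_j$. Otherwise, the triangle inequality gives $h_j\le2k_j+2e_j$. With (9), we obtain
$$\sum_{j\in I_\ell}h_j\le24p\mu^2 .$$

Consider the $\sqrt b$-Lipschitz function
$$f(G)=\Big(\sum_{j\in I_\ell}(\bar Fy)_j^2\Big)^{1/2}.$$
We have just shown that $\mathbb E_G[f^2\mathbf 1_{\mathcal G}]\le24p\mu^2$. Therefore
$$\tfrac12\mathbb E_Gf\le\mathbb E_G[f\mathbf 1_{\mathcal G}]+\mathbb E_G|f-\mathbb E_Gf|\le5\mu\sqrt p+\sqrt b .$$
By (T1), except with probability $e^{-3\rho}$,
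$$f\le\mathbb E_Gf+\sqrt{6\rho b}=O(\mu\sqrt p).$$

*3) Union bound:* Outside $G$-probability $2ne^{-\rho}$, the last bound holds for all $\ell$ and all $y\in\mathcal N$. On $\mathcal G$ we then have
$$\|D_\ell^{1/2}F\|\le2\max_{y\in\mathcal N}\|D_\ell^{1/2}Fy\|=O(\mu)\qquad\text{for every }\ell .$$
Together with $\|F\|\le\mu$, this proves the lemma. ∎
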